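\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\frX}{\mathfrak{X}}
\newcommand{\frY}{\mathfrak{Y}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A homotopy projective plane of general type]
{A homotopy projective plane of general type with an $E_8$-point --
the limits of Keum's rationality criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

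\begin{abstract}
By a theorem of Keum, a complex projective surface $S$ with quotient
singularities, $b_2(S)=1$ and $H_1(S^0,\bbZ)=0$ is rational if each singular
point is resolved by at most 3 curves.

We show that without this bound $S$ can be of general type, even if it is
Gorenstein and has just one singular point. We construct a simply connected
numerical Godeaux surface whose canonical model has a point of type $E_8$, and
is therefore homotopy equivalent to $\bbC\bbP^2$. Among surfaces with
$H^2(S,T_S)=0$, we prove that 4 curves still force rationality, and that 7 is
the optimal bound which excludes general type.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a complex projective surface with quotient singularities, $S^0$ its
smooth part and $f:S'\to S$ its minimal resolution. Koll\'ar \cite{Ko1}
conjectured that $S$ is rational when $b_2(S)=1$ and $\pi_1(S^0)$ is trivial.
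Keum studied this question under the homological conditions
\begin{equation}\label{star}
H^2(S,\bbQ)\cong\bbQ,\qquad H_1(S^0,\bbZ)=0,
\end{equation}
and obtained the following criterion.

\begin{theorem}[\cite{Ke}, Theorem 1.2]\label{keum}
If \eqref{star} holds and no fibre of $f$ has more than $3$ components, then
$S$ is rational.
\end{theorem}

He also showed that a singular, non-rational $S$ with \eqref{star} and with
only rational double points must be of general type, with a single singular
point of type $E_8$, $E_7$, $E_6$, $D_5$ or $A_4$
(\cite{Ke}, Proposition 4.3). Later work bounded the number of singular points
\cite{HK, JPP2} and listed the singularity types of small index
\cite{HKO, JPP1}. These lists do not decide Keum's five cases, since each of
the five types also occurs on a del Pezzo surface. Simply connected numerical
Godeaux surfaces with smaller configurations, such as $2A_3$, are known
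\cite{PSU}, but to our knowledge none of the five cases has been realized or
excluded. They are part of Koll\'ar's problem of classifying integral and
rational homology projective planes (\cite{Ko2}, Problem 26).

In this paper we show that the first case occurs.

\begin{theorem}\label{main}
There is a complex projective surface $S$ such that
\begin{itemize}
\item[(1)] $S$ has exactly one singular point, a rational double point of type
$E_8$;
\item[(2)] $K_S$ is ample, and $S'$ is a minimal surface of general type with
$p_g=q=0$ and $K_{S'}^2=1$;
\item[(3)] $S$ satisfies \eqref{star};
\item[(4)] $S$ and $S'$ are simply connected, and $S$ is homotopy equivalent to
$\bbC\bbP^2$;
\item[(5)] $H^2(S,T_S)=0$.
\end{itemize}
\end{theorem}

Property (5) says that there are no local-to-global obstructions to deforming
$S$. For such surfaces we can raise the bound in Theorem \ref{keum}, and say
exactly where general type begins.

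\begin{theorem}\label{crit}
Assume that $S$ satisfies \eqref{star} and $H^2(S,T_S)=0$.
\begin{itemize}
\item[(1)] If no fibre of $f$ has more than $4$ components, then $S$ is
rational.
\item[(2)] If $S'$ is of general type, then $K_S^2=1$ and $S$ has exactly one
singular point, of type $E_8$. In particular, $S'$ is not of general type if no
fibre of $f$ has more than $7$ components, and the number $7$ is optimal.
\end{itemize}
\end{theorem}

We do not determine $\pi_1(S^0)$ for the surface of Theorem \ref{main}. Thus the
theorem disproves the homological form \eqref{star} of Koll\'ar's conjecture in
the Gorenstein and general type cases, but we do not claim that it disproves the
form with $\pi_1(S^0)=\{1\}$.

We obtain $S$ by lifting a rational surface $X$ of characteristic 7, which has
an $E_8$-point and a Wahl point. The group $H^2(X,T_X)$ has dimension at most
one, and we show that the smoothing parameter of the Wahl point absorbs any
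obstruction lying in it. So $X$ lifts to characteristic 0 together with its
$E_8$-point. The curves used to build $X$ do not exist in characteristic 0, and
this forces the Wahl point to be smoothed in the lift.

The construction of surfaces with $p_g=0$ by smoothing Wahl points is due to Lee
and Park \cite{LP}, and was carried to positive characteristic by Lee and
Nakayama \cite{LN}. We use index one covering stacks as in Hacking \cite{Ha}.
The idea of computing $\pi_1$ by comparing two lifts of one singular surface of
characteristic $p$ is that of Rana, Tevelev and Urz\'ua \cite{RTU}. The
Riemann--Roch count behind Theorem \ref{crit} is modelled on the one of Flenner
and Zaidenberg \cite{FZ} for $\bbQ$-acyclic surfaces.

Throughout, $k$ is an algebraic closure of $\mathbb{F}_7$, $W$ is its ring of
Witt vectors, and $L=W[1/7]$. We fix an embedding $L\subset\bbC$, and use it to
form the {\it complex fibre} of a $W$-scheme.

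\section{Preliminaries}

We first recall the deformation theory that we need. The symbol $\Omega^1$
always means K\"ahler differentials, not their reflexive hull.

\begin{proposition}\label{def}
Let $\frY$ be a proper, normal, two-dimensional Deligne--Mumford stack over $k$,
with hypersurface singularities and with stabilizers of order prime to $7$.
Assume that its coarse space $Y$ is projective, and that
$$H^2(Y,\calO_Y)=0,\qquad H^0(\frY,\Omega^1_{\frY}\otimes\omega_{\frY})=0.$$
Then the deformations of $\frY$ over Artin local $W$-algebras have a hull
$R=W[[t_1,\dots,t_n]]$. The coarse space of the versal formal deformation is the
completion of a flat projective $R$-scheme.
\end{proposition}

\begin{proof}
The cotangent complex of $\frY$ is $\Omega^1_{\frY}$. So there is a hull, and
the obstructions lie in $\Ext^2(\Omega^1_{\frY},\calO_{\frY})$ \cite{Il}. By
Serre duality on $\frY$ \cite{Ni}, this group is dual to
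$H^0(\Omega^1_{\frY}\otimes\omega_{\frY})=0$. For tame stacks, passing to the
coarse space preserves flatness and commutes with base change \cite{AOV}. An
ample line bundle on $Y$ lifts because $H^2(\calO_Y)=0$, and Grothendieck's
existence theorem applies.
\end{proof}

Next we describe the Wahl singularity
$$Q=\bbA^2_{s,t}/\tfrac{1}{289}(1,67).$$
Its minimal resolution has a chain $D=D_1+\dots+D_7$ of smooth rational curves,
with the self-intersections of Table 1. Conversely, the contraction of such a
chain on a surface over $k$ is \'etale locally isomorphic to $Q$
(\cite{LN}, Section 3). Put $a=s^{17}$, $b=t^{17}$, $c=st$. Then $Q=V/\mu_{17}$,
where
$$V=\{ab=c^{17}\}$$
is the index one cover and $\mu_{17}$ acts with weights $(1,-1,4)$. The
invariant part of $T^1_V=k[c]/(c^{16})$ consists of the constants, so the
versal equivariant deformation of $V$ is $ab=c^{17}+h$.

\begin{table}[h]
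\begin{center}
\begin{tabular}{|l||r|r|r|r|r|r|r|}
\hline
$i$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$\\ \hline
$-D_i^2$ & $5$ & $2$ & $2$ & $7$ & $2$ & $2$ & $2$\\ \hline
$o_i=\ord_{D_i}(c^{17})$ & $4$ & $3$ & $2$ & $1$ & $5$ & $9$ & $13$\\ \hline
\end{tabular}
\end{center}
\caption{}
\end{table}

The numbers $o_i$ are determined by $o_{i-1}+D_i^2\,o_i+o_{i+1}=0$ and
$o_0=o_8=17$. The discrepancy of $D_i$ is $-1+o_i/17$.

Let $\zeta$ be a coordinate on $D_4$ with $\zeta=0$ at $D_4\cap D_5$ and
$\zeta=\infty$ at $D_4\cap D_3$. Put $\Theta=\frac{ds}{s}\wedge\frac{dt}{t}$, and
write $K$ for the canonical bundle of the resolution. The bundle
$\Omega^1(\log D)|_{D_4}$ has the frame
$$\alpha=d\log(c^{17})|_{D_4},\qquad \frac{d\zeta}{\zeta}.$$
The 2-form $c^{17}\Theta$ has order $o_i-1$ along $D_i$. Hence its restriction
$\kappa$ to $D_4$ is a section of $K|_{D_4}$ with
\begin{equation}\label{kappa}
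\operatorname{div}(\kappa)=4[0]+[\infty].
\end{equation}

\begin{lemma}\label{local}
Let $\sigma$ be a section of $\Omega^1\otimes K$ on the punctured spectrum of
the complete local ring of $Q$ over $k$.
\begin{itemize}
\item[(1)] It extends to a section of $\Omega^1(\log D)\otimes K$ on the minimal
resolution, and
$$\sigma|_{D_4}=\Big(A(\zeta)\,\alpha+B(\zeta)\,\frac{d\zeta}{\zeta}\Big)
\otimes\kappa$$
for Laurent polynomials $A$ and $B$.
\item[(2)] If the pull-back of $\sigma$ extends to a section of
$\Omega^1_V\otimes\omega_V$, then the constant term of $B$ is zero.
\end{itemize}
\end{lemma}

\begin{proof}
The pull-back of $\sigma$ to $\Spec k[[s,t]]$ is regular. So
$$\sigma=\sum s^it^j\,v_{ij}\otimes\Theta,\qquad
v_{ij}\in k\,\frac{ds}{s}+k\,\frac{dt}{t},$$
where the sum is over invariant monomials with $i,j\ge1$. Such monomials vanish
along $D$, so $s^it^j\Theta$ is regular on the resolution. The forms $v_{ij}$
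are constant combinations of $d\log(c^{17})$ and $d\log\zeta$, where up to a
scalar we regard $\zeta$ as a Laurent monomial. The terms that survive on $D_4$
are those whose monomial has order one along $D_4$, that is, equals $c^{17}$
times a power of $\zeta$. This proves (1). It also shows that the constant term
of $B$ vanishes exactly when $v_{17,17}$ is a multiple of $dc/c$.

The sheaf $\omega_V$ is generated by $c\Theta$. In (2) we therefore have
$$\sigma=(f_1\,da+f_2\,db+f_3\,dc)\otimes c\Theta$$
with $f_i$ regular on $V$. The term $v_{17,17}$ comes from the part of the
bracket of bidegree $(16,16)$ in $(s,t)$. Since $da$ and $db$ have bidegrees
$(17,0)$ and $(0,17)$, this part is a multiple of $c^{15}dc$.
\end{proof}

Finally, we use the following case of the Lefschetz theorem for
quasi-projective varieties.

\begin{theorem}[\cite{GM}, Part II, 1.2]\label{lef}
Let $Y$ be a normal complex projective surface with smooth part $Y^0$. Let $N$
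be a regular neighbourhood of the support of an effective ample divisor. Then
$\pi_1(N\cap Y^0)\to\pi_1(Y^0)$ is surjective.
\end{theorem}

\section{Proof of Main Theorem}

In this section we prove Theorem \ref{main}. Let $u,w,x,y$ be coordinates on
$\bbP(1,1,2,3)$, and put
$$\Phi=x(x+u^2)^2+u^5w,\qquad g=x+uw+2w^2.$$
The construction rests on the following identity over $\bbZ$:
\begin{equation}\label{seven}
\Phi\equiv 7u^3w^3+2w^4(u^2-6uw-4w^2)\pmod{g}.
\end{equation}

Let $Z$ be the surface $y^2=\Phi$ over $k$. It is a Gorenstein del Pezzo surface
with $\omega_Z=\calO_Z(-1)$ and $K_Z^2=1$. The complement of the irreducible
curve $u=0$ is an affine plane with coordinates $x,y$, so $Z$ is rational of
Picard number 1. Its only singular point is $P=(0:1:0:0)$. The local equation
there is
$$y^2=x^3+u^5+2u^2x^2+u^4x,$$
so $P$ is of type $E_8$. In characteristic 7 such a point is \'etale locally the
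quotient of $\bbA^2$ by the binary icosahedral group, of order 120 \cite{Ar}.

Consider the irreducible curves
$$F=\{w=0\}\in|-K_Z|,\qquad \Gamma=\{g=0\}\in|-2K_Z|.$$
They avoid $P$ and meet only at $q=(1:0:0:0)$. The curve $F$ is the cubic
$y^2=x(x+1)^2$. It has a node at $x=-1$ and is smooth at $q$. By \eqref{seven},
$\Gamma$ is the rational curve $y^2=2w^4(u^2-6uw-4w^2)$. Its only singular point
is a tacnode at $q$, with tangent transversal to $F$. We blow up seven times.
\begin{itemize}
\item[(i)] Blow up $q$, and call the exceptional curve $D_3$. The strict
transform of $\Gamma$ has a node on $D_3$. Blow up this node to get $D_2$. Then
blow up one of the two points in which the strict transform of $\Gamma$ meets
$D_2$, to get $E'$.
\item[(ii)] Blow up the node of $F$ to get $D_5$. Choose one branch of the node,
and blow up three more times the point where that branch meets the newest
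exceptional curve. This gives $D_6$, $D_7$ and $E$, in this order.
\end{itemize}
Let $X'$ be the resulting surface. Let $D_1$ and $D_4$ be the strict transforms
of $\Gamma$ and $F$, and keep the other names for strict transforms. Then
$$D_1^2=4-4-4-1=-5,\qquad D_4^2=1-1-4-3=-7,$$
and $D=D_1+\dots+D_7$ is the chain of Table 1. The divisor $D+E+E'$ has simple
normal crossings. The $(-1)$-curve $E$ meets $D_4$ and $D_7$, and the
$(-1)$-curve $E'$ meets $D_1$ and $D_2$.

Let $\rho:X'\to X$ be the contraction of $D$. Then $X$ is a rational projective
surface of Picard number 1 with two singular points $P$ and $Q$, and
$H^1(\calO_X)=H^2(\calO_X)=0$. From Table 1,
\begin{equation}\label{KX}
K_X^2=-6+3\cdot\frac{13}{17}+5\cdot\frac{16}{17}=1,\qquad
\rho^*K_X\cdot E=-1+\frac{16}{17}+\frac{4}{17}>0.
\end{equation}
Thus $K_X$ is ample. Let $X^0=X\setminus\{P,Q\}$, and put $\lambda=g/w^2$.

\begin{lemma}\label{unique}
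Every section of $\Omega^1\otimes K$ on $X^0$ is a constant multiple of the
rational section given in the chart $u=1$ of $Z$ by
$$\sigma_0=\frac1y\Big((1+w+3w^2+2g)\frac{d\lambda}{\lambda}
-2\frac{dw}{w}\Big)\otimes(dx\wedge dy).$$
\end{lemma}

\begin{proof}
Let $\sigma$ be a section. By Lemma \ref{local}(1), as a rational section on $Z$
it has at most logarithmic poles along $F+\Gamma$, and no other poles. On the
smooth part of $Z$ we have $\Omega^1\otimes K\cong T_Z(-2)$. So $wg\sigma$ is a
section of the reflexive sheaf $T_Z(1)$, tangent to $F$ and $\Gamma$. By the
Euler sequence and $H^1(\calO_Z(1))=0$, it comes from a derivation $\delta$ of
degree 1 of the ring $k[u,w,g,y]/(y^2-\Phi)$, with $\delta w\in(w)$ and
$\delta g\in(g)$. Subtracting a linear form times the Euler derivation, we may
assume $\delta w=0$.

For reasons of degree, $\delta u$ and $\delta g$ lie in $k[u,w,g]$, and hence so
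does $\delta\Phi=2y\,\delta y$. Therefore $\delta y$ is $y$ times a linear form.
Setting $w=1$, we get
$$\delta u=p(u)+\gamma g,\qquad \delta g=l(u)g,\qquad \delta\Phi=m(u)\Phi,$$
where $\gamma\in k$, $\deg p\le2$ and $\deg l,\deg m\le1$. Over $k$ we have
$\Phi=g^3+\Phi_2g^2+\Phi_1g+\Phi_0$, with
$$\Phi_2=2u^2-3u-6,\qquad \Phi_1=(u^2-u-2)(u^2-3u-6),\qquad
\Phi_0=2(u^2+u+3).$$
The coefficients of $g^0$, $g^1$ and $g^3$ in $\delta\Phi=m\Phi$ give
$$p\Phi_0'=m\Phi_0,\qquad p\Phi_1'+\gamma\Phi_0'=(m-l)\Phi_1,\qquad
\gamma\Phi_2'+3l=m.$$
As $\Phi_0$ has distinct roots, the first equation gives $p=\mu(u^2+u+3)$ and
$m=\mu(2u+1)$ for some $\mu\in k$. The terms in $u^5$ of the second show that
the coefficient of $u$ in $l$ is $-2\mu$. The third then gives $\gamma=2\mu$ and
$3l(0)=7\mu=0$. In the chart $w=1$, where $\lambda=g$, the vector field is thus
a multiple of
$$(u^2+u+3+2\lambda)\,\partial_u-2u\lambda\,\partial_\lambda.$$
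In this chart $K_Z$ is generated by $\theta=du\wedge d\lambda/y$. Contracting
the vector field with $\theta$ and dividing by $\lambda$, we find that $\sigma$
is a multiple of
$$\frac1y\Big((u^2+u+3+2\lambda)\frac{d\lambda}{\lambda}+2u\,du\Big)
\otimes\theta.$$
To pass to the chart $u=1$, replace $(u,\lambda,y)$ by $(1/w,\,g/w^2,\,y/w^3)$.
Since $w\theta=dx\wedge dw/y=2\,dx\wedge dy$, the result is $2\sigma_0$.
\end{proof}

\begin{lemma}\label{vanish}
Let $\sigma$ be a section of $\Omega^1\otimes K$ on $X^0$ whose pull-back to the
completed index one cover of $Q$ extends to a section of
$\Omega^1_V\otimes\omega_V$. Then $\sigma=0$.
\end{lemma}

\begin{proof}
If not, we may assume $\sigma=\sigma_0$. We compute its restriction to $D_4$.
Parametrize $F$ by $x=\tau^2$, $y=\tau(1+\tau^2)$. Scale $\zeta$ so that
$\zeta=1$ at $D_4\cap E$. Then $\tau=0$ is the point $\zeta=\infty$, and
$\tau=\pm\sqrt{-1}$ are the points $\zeta=0,1$.

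Along $F$ we have $g=x$ and $-2\,dw/w=d\lambda/\lambda-dx/x$. Hence
\begin{equation}\label{res}
\sigma_0|_{D_4}=\Big(2\frac{d\lambda}{\lambda}
-\frac{2\,d\tau}{\tau(1+\tau^2)}\Big)\otimes\frac{dx\wedge dy}{\tau}.
\end{equation}
We rewrite each term using $\alpha$, $\zeta$ and $\kappa$.

First, comparing residues gives
$$-\frac{2\,d\tau}{\tau(1+\tau^2)}=\frac{d\zeta}{\zeta}+\frac{d\zeta}{\zeta-1}.$$

Second, $\lambda$ has orders $0,-2,-4,-10$ along $D_3,D_4,D_5,E$, while $c^{17}$
has orders $2,1,5,0$. So $\lambda c^{34}$ restricts on $D_4$ to a non-zero
multiple of $\zeta^6(\zeta-1)^{-10}$, and
$$\frac{d\lambda}{\lambda}\Big|_{D_4}
=-2\alpha+6\frac{d\zeta}{\zeta}-10\frac{d\zeta}{\zeta-1}.$$

Third, $dx\wedge dy$ has orders $1,1,4$ along $D_3,D_5,E$. It has a simple pole
along $u=0$, which meets $D_4$ transversally at $\tau=\infty$. So the section
$(dx\wedge dy)/\tau$ of $K_{X'}|_{D_4}$ has divisor $[0]+4[1]$ in the coordinate
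$\zeta$. By \eqref{kappa}, it is a non-zero multiple of
$\zeta^{-3}(\zeta-1)^4\kappa$.

Up to a non-zero constant, \eqref{res} is therefore
$$\Big(-4\alpha+13\frac{d\zeta}{\zeta}-19\frac{d\zeta}{\zeta-1}\Big)
\otimes\zeta^{-3}(\zeta-1)^4\kappa.$$
In the notation of Lemma \ref{local},
$$B=13\,\zeta^{-3}(\zeta-1)^4-19\,\zeta^{-2}(\zeta-1)^3.$$
Its constant term is $-52+57=5$, which is non-zero in $k$. This contradicts
Lemma \ref{local}(2).
\end{proof}

We attach to $X$ two stacks $\frX$ and $\frY$ with coarse space $X$. Both agree
with $X$ over $X^0$ and have the chart $[V/\mu_{17}]$ at $Q$. Near $P$, the
stack $\frY$ is $X$ itself, whereas $\frX$ is the smooth stack whose stabilizer
is the binary icosahedral group. The sheaf $\Omega^1$ of a normal hypersurface
is torsion free. So Lemma \ref{vanish} shows that Proposition \ref{def} applies
to both stacks.

Choose a $W$-point of the hull of $\frX$. It gives a flat projective $W$-scheme
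$\calX$ with closed fibre $X$. Since 120 is invertible in $W$, the group action
at $P$ can be linearized. Hence the complete local ring of $\calX$ at $P$ is the
ring of invariants of a linear action of the binary icosahedral group on a power
series ring in two variables over $W$. At $Q$ the complete local ring is
\begin{equation}\label{h}
\big(W[[a,b,c]]/(ab-c^{17}-h)\big)^{\mu_{17}}
\qquad\text{for some } h\in7W.
\end{equation}

\begin{lemma}\label{smooth}
We have $h\neq0$.
\end{lemma}

\begin{proof}
Suppose $h=0$. Then $\calX$ has a constant toric singularity along a section
through $Q$, and the toric resolution gives a lift of $(X',D_1,\dots,D_7)$ to
$W$. The $(-1)$-curves $E$ and $E'$ lift as well, because their normal bundles
have no $H^1$. The complex fibre thus contains the same normal crossing
configuration $D+E+E'$, and there we can reverse the blow-ups (i) and (ii).

We obtain a complex surface $\bar Z$ with $p_g=q=0$, $K_{\bar Z}^2=1$ and one
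$E_8$-point. It carries irreducible curves $\bar F$ and $\bar\Gamma$, of
anticanonical degrees 1 and 2, which avoid the singular point. The curve
$\bar F$ has a node, and $\bar\Gamma$ has a tacnode at a smooth point $\bar q$
of $\bar F$. By Noether's formula $\bar Z$ has Picard number 1. So it is a del
Pezzo surface, $\bar F\in|-K_{\bar Z}|$ and $\bar\Gamma\in|-2K_{\bar Z}|$.

Write $\bar Z$ in Weierstrass form $y^2=x^3+f_4(u,w)x+f_6(u,w)$, with the
singular point on $u=0$ and with $\bar F=\{w=0\}$. Since the point is of type
$E_8$, $u^4$ divides $f_4$, and $u^5$ is the exact power of $u$ dividing $f_6$.
The equation is therefore $y^2=C(x,u^2)+u^5w$ after scaling $w$, where $C$ is a
cubic form, monic in $x$. As $\bar F$ is nodal, $C$ has one simple and one
double root. Translating $x$ and scaling $u$ and $w$, we reach the equation
$y^2=\Phi$.

Being irreducible, $\bar\Gamma$ is given by equating $x$ to a quadratic form in
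$u,w$. Its singular point $\bar q$ lies on $y=w=0$ and is not the node of
$\bar F$, so $\bar q=(1:0:0:0)$. Thus $\bar\Gamma$ is
$x=\beta_1uw+\beta_2w^2$. In the chart $u=1$ it is the curve
$$y^2=(\beta_1+1)w+(\beta_2+2\beta_1^2)w^2
+(4\beta_1\beta_2+\beta_1^3)w^3+O(w^4).$$
A tacnode requires all three coefficients to vanish. The first two give
$\beta_1=-1$ and $\beta_2=-2$, and then the third equals 7. This is a
contradiction.
\end{proof}

From now on $S$ is the complex fibre of $\calX$. Since $h\ne0$, the surface
$ab=c^{17}+h$ is smooth over $L$ and $\mu_{17}$ acts freely on it. So $S$ has
exactly one singular point, of type $E_8$. To find $\pi_1(S)$ we use a second
lift of $X$, which smooths $P$ and keeps $Q$.

\begin{lemma}\label{second}
There is a formal deformation of $\frY$ over $W$ whose coarse space algebraizes
to a $W$-scheme $\calX_1$ with the following property. The complex fibre $X_1$
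has a single singular point $Q_1$, which specializes to $Q$, and
$X_1\setminus\{Q_1\}$ is simply connected.
\end{lemma}

\begin{proof}
For $e\in W$, consider the lift
$$y^2=\Phi-7u^3w^3+7ew^6$$
of $Z$. It is smooth over $W$ along $w=0$. In the chart $w=1$ its generic fibre
is a level set of a fixed polynomial, and so is smooth for all but finitely many
$e$. Fix such an $e$. The curve $w=0$ is still the nodal cubic. By
\eqref{seven}, the curve $g=0$ is
$$y^2=w^4\big(2u^2-12uw+(7e-8)w^2\big),$$
which has a tacnode along the section $(1:0:0:0)$. The branches of the node and
of the tacnode are defined over $W$. So the blow-ups (i) and (ii) can be done
along sections, and give a lift $\calX'$ of $X'$ together with $D+E+E'$.

On the toric resolution of $Q$ we have $H^1(T(-\log D))=0$. Indeed,
$T(-\log D)$ contains a trivial bundle of rank two with quotient supported on
two affine curves. Hence, modulo each $7^n$, our lift is isomorphic to the toric
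one over an \'etale neighbourhood of $Q$. It follows that the sheaves
$\rho_*(\calO_{\calX'}/7^n)$ define a formal lift of $X$ which has the form
\eqref{h} at $Q$, with $h=0$. This lift is thus the coarse space of a
deformation of $\frY$. It algebraizes to a flat projective $W$-scheme $\calX_1$,
and $\rho$ algebraizes to a morphism $\calX'\to\calX_1$ which contracts the
chain.

The surface $X_1$ is obtained by contracting a chain on a smooth rational
surface, so it is simply connected. Therefore
$\Pi=\pi_1(X_1\setminus\{Q_1\})$ is normally generated by the fundamental group
of the link of $Q_1$. The latter is cyclic of order 289, generated by a meridian
$\eta$ of $D_7$. By Mumford's relations \cite{Mu}, the meridians of
$D_6,D_5,D_4$ are $\eta^2,\eta^3,\eta^4$.

The image of the lift of $E$ is a $\bbQ$-Cartier divisor on $\calX_1$. It is
ample on $X$, which has Picard number 1, and hence it is ample on $X_1$. Let $N$
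be a regular neighbourhood of this curve in $X_1$. Up to homotopy,
$N\setminus\{Q_1\}$ is the link with the annulus $E\setminus D$ attached along
meridians of $D_7$ and $D_4$. By Theorem \ref{lef}, $\Pi$ is generated by $\eta$
and one further element $\ell$, and these satisfy
$$\eta^{289}=1,\qquad \ell\eta\ell^{-1}=\eta^{-4}.$$
So $\langle\eta\rangle$ is a normal subgroup. As it normally generates $\Pi$, it
equals $\Pi$. Then $\ell$ commutes with $\eta$, so $\eta^5=\eta^{289}=1$, and
$\Pi$ is trivial.
\end{proof}

\begin{lemma}\label{pi}
The surface $S$ is simply connected.
\end{lemma}

\begin{proof}
Let $\calU\to\Spec R$, with $R=W[[t_1,\dots,t_n]]$, be the family that
Proposition \ref{def} attaches to $\frY$. A deformation of $\frX$ gives one of
$\frY$ by passing to the coarse space near $P$. So $\calX$ and $\calX_1$ are
both pull-backs of $\calU$ along $W$-points of $R$.

The locus where $\calU\to\Spec R$ is not smooth is finite over the complete ring
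$R$. It is thus the disjoint union of a part through $P$ and a part through $Q$.
The first misses the generic fibre of $\calX_1$, and the second misses the
generic fibre of $\calX$. So neither dominates $\Spec R$, and the generic fibre
of $\calU$ is smooth.

Over $R[1/7]$, the family descends to a flat projective family over a finitely
generated $L$-subalgebra $R_0$. The ring $R_0\otimes_L\bbC$ is a domain, because
it embeds in $\bbC[[t_1,\dots,t_n]]$. Thus $S$ and $X_1$ are fibres of one flat
projective family over an irreducible complex variety, with smooth general
fibre. The smooth fibres are all diffeomorphic to one manifold $U$. Restricting
the family to discs, we see that $U$ is a smoothing both of $X_1$ and of $S$.

In particular, $U$ is obtained from $X_1$ by replacing a cone neighbourhood of
$Q_1$ with a Milnor fibre $M$. Since $M$ is a Stein domain of complex dimension
two, $\pi_1(\partial M)\to\pi_1(M)$ is surjective. Lemma \ref{second} and van
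Kampen's theorem give $\pi_1(U)=\{1\}$. Finally, $S$ is obtained from $U$ by
collapsing a connected Milnor fibre to a point, so $\pi_1(S)=\{1\}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
We have already proved (1). By the local descriptions at $P$ and $Q$, the
divisor $17K_{\calX/W}$ is Cartier. So \eqref{KX} shows that $K_S$ is ample with
$K_S^2=1$. By semicontinuity, $H^1(\calO_S)=H^2(\calO_S)=0$. Since
$K_{S'}=f^*K_S$, we get (2).

Noether's formula gives $b_2(S')=9$, so $b_2(S)=1$. The link of an $E_8$-point
is an integral homology sphere. Hence $H_1(S^0,\bbZ)\cong H_1(S,\bbZ)$, which is
zero by Lemma \ref{pi}. This proves (3).

The exceptional set of $f$ is a tree of spheres, so
$\pi_1(S')\cong\pi_1(S)=\{1\}$. The space $S$ is a simply connected integral
homology manifold with $b_2=1$ and $K_S^2=1$. By Poincar\'e duality its
cohomology ring is $\bbZ[K_S]/(K_S^3)$. A cellular map $S\to\bbC\bbP^\infty$
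classifying $K_S$ has image in $\bbC\bbP^2$, and the map $S\to\bbC\bbP^2$
induces an isomorphism on cohomology. By Whitehead's theorem it is a homotopy
equivalence. This proves (4).

By Serre duality, $H^2(S,T_S)$ is dual to $H^0(S^0,\Omega^1\otimes K)$. Suppose
the latter has a non-zero element, which we may take to be defined over $L$.
After multiplication by a power of 7, it becomes a section $\sigma$ of
$\Omega^1_{\calX/W}\otimes\omega_{\calX/W}$ on the smooth locus of $\calX$ over
$W$, with non-zero reduction modulo 7. Pull $\sigma$ back to the spectrum of the
three-dimensional Cohen--Macaulay ring $W[[a,b,c]]/(ab-c^{17}-h)$. As $h\neq0$,
it is defined outside the closed point. The module of continuous differentials
over $W$ has a free resolution of length one, so it has depth at least two, and
$\sigma$ extends over the closed point. The reduction of $\sigma$ then
contradicts Lemma \ref{vanish}. This proves (5).
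\end{proof}

\section{The Unobstructed Case and Further Discussion}

In this section $S$ is any non-rational complex projective surface with quotient
singularities satisfying \eqref{star}. We use the following facts from
\cite{Ke} (Proposition 2.3, Lemma 2.5 and Lemma 3.4).
\begin{itemize}
\item[(a)] The surface $S'$ has $p_g=q=0$, $H_1(S',\bbZ)=0$ and Kodaira
dimension 1 or 2. In particular $K_S$ is ample.
\item[(b)] The exceptional curves of $f$ span a primitive sublattice of
$H^2(S',\bbZ)$. The determinants of its summands over the different singular
points are pairwise coprime.
\end{itemize}

Write $K=K_{S'}$ and $f^*K_S=K+\Delta$, and now let $D$ denote the reduced
exceptional divisor of $f$. Let $r$ be the number of singular points that are
not rational double points, and let $D'$ be the part of $D$ over them. The
coefficients of $\Delta$ lie in $[0,1)$, and $\lceil\Delta\rceil=D'$. Put
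$$\nu=K\cdot(K+D)=K\cdot(K+D').$$

\begin{lemma}\label{count}
We have $h^0(2K)+r-1\le\nu\le1+h^2(S,T_S)$.
\end{lemma}

\begin{proof}
We have $2K+D'=K+\lceil f^*K_S\rceil$ and $D'\cdot(K+D')=-2r$. By
Kawamata--Viehweg vanishing and Riemann--Roch, $h^0(2K+D')=1+\nu-r$. This gives
the first inequality.

The divisor $D$ has $9-K^2$ components $C$, and $C^2=-2-K\cdot C$ for each.
Hence
$$\chi(T_{S'}(-\log D))=2K^2-10-\sum_C(C^2+1)=\nu-1.$$
There are no vector fields on $S'$, since it is regular and not ruled. Moreover
$H^2(T_{S'}(-\log D))$ is dual to $H^0(\Omega^1(\log D)\otimes K)$, which is a
subspace of $H^0(S^0,\Omega^1\otimes K)=H^2(S,T_S)^*$. This gives the second
inequality.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{crit}]
Assume that $S$ is not rational and $H^2(S,T_S)=0$. By Lemma \ref{count},
$\nu\le1$ and $h^0(2K)+r\le2$.

\medskip\noindent
Case 1. $S'$ is of general type.

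\medskip\noindent
Then $h^0(2K)\ge2$, so $r=0$ and $K^2=\nu=1$. The divisor $D$ consists of eight
$(-2)$-curves. By (b) they span $K^\perp$, which is even, unimodular and
negative definite of rank 8. So $D$ is of type $E_8$. Together with Theorem
\ref{main}, this proves (2).

\medskip\noindent
Case 2. $S'$ has Kodaira dimension 1.

\medskip\noindent
Then $h^0(2K)\ge1$ by Castelnuovo's criterion, and $r\ge1$ because $K$ is not
big. So $r=\nu=1$.

We claim that $S'$ is minimal. Write $K=K_0+\sum G_i$, where $K_0$ is the
pull-back of the canonical class of the minimal model and the $G_i$ are the
total transforms of the successive exceptional curves. Note that
$K+D'=f^*K_S+(D'-\Delta)$. The class $K_0$ is nef and not numerically trivial,
so
$$K_0\cdot(K+D')\ge K_0\cdot f^*K_S>0.$$
Each $G_i$ contains a $(-1)$-curve, which is not contracted by $f$, so
$G_i\cdot f^*K_S>0$. Only one irreducible curve meets $G_i$ negatively, and the
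intersection number is $-1$. Thus $G_i\cdot(D'-\Delta)>-1$, and the integer
$G_i\cdot(K+D')$ is non-negative. It is positive when $G_i$ is itself a
$(-1)$-curve. If $S'$ were not minimal, adding these numbers would give
$\nu\ge2$. This proves the claim.

Hence $K^2=0$ and $K\cdot D=1$. So $D$ consists of one $(-3)$-curve and eight
$(-2)$-curves, and $K$ is a primitive class. By (b), the $(-2)$-curves span a
primitive sublattice $\Lambda$ of corank one in $K^\perp$. Therefore $\Lambda$
embeds in $K^\perp/\bbZ K\cong E_8$ with finite cyclic cokernel. By the
classification of root sublattices of $E_8$, it is one of
$$E_8,\ D_8,\ A_8,\ E_7+A_1,\ A_7+A_1,\ E_6+A_2,\ D_5+A_3,\ A_5+A_2+A_1,\
2A_4.$$
If no fibre of $f$ has more than 4 components, then $\Lambda=2A_4$ and $S$ has
two points of type $A_4$. This contradicts (b). Case 1 is also impossible under
this bound, and (1) follows.
\end{proof}

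\begin{remark}
In the four remaining cases of \cite{Ke}, Proposition 4.3, of types $E_7$,
$E_6$, $D_5$ and $A_4$, we have $K^2=2,3,4,5$. Lemma \ref{count} gives
$h^2(S,T_S)\ge K^2-1>0$. So $E_8$ is the only one of the five cases that occurs
with $H^2(S,T_S)=0$. We do not decide whether the other four occur. In
particular, the type $A_4$ prevents us from removing the hypothesis on
$H^2(S,T_S)$ from Theorem \ref{crit}(1).
\end{remark}

\end{document}
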